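# Mixed Packing and Covering in Depth Õ(1/ε), and the Limits of Width-Independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic, width-independent algorithm for mixed packing–covering linear programs with depth Õ(1/ε) and work Õ(N/ε). The same iteration bound holds when the packing constraint is semidefinite, and it gives depth Õ(1/ε) for α-fair packing, uniformly in α. Two hardness theorems show that this is essentially as far as one can go, unless all of P can be substantially parallelized. First, the exponent of 1/ε in the depth cannot be lowered by any algorithm with quasi-polynomial work. Second, semidefinite *covering* constraints admit no width-independent parallel solver at all.

## 1. Introduction

Let $P_1,\dots,P_n$ be positive semidefinite (PSD) matrices of order $m_p$, and let $C\in\mathbb R_{\ge0}^{m_c\times n}$. We study the problem

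$$\text{find } x\ge0\quad\text{with}\quad P(x):=\sum_j x_jP_j\preceq I,\qquad Cx\ge\mathbf 1. \tag{MPC}$$

To *ε-solve* (MPC) is to return $x\ge 0$ with $P(x)\preceq(1+\varepsilon)I$ and $Cx\ge\mathbf 1$, or to report correctly that (MPC) is infeasible. Diagonal $P_j$ give mixed packing–covering LPs. A single covering row, with binary search, gives packing SDPs.

Put $m=\max(3,m_p+m_c)$, and let $N$ be $m+n$ plus the number of nonzero input entries. The notation Õ hides powers of $\log(N/\varepsilon)$. A bound is *width-independent* if it depends at most polylogarithmically on the magnitudes of the entries.

### Best previous results

- **Pure packing or covering LPs.** The line of work begun by Luby and Nisan [LN93] recently reached depth Õ(1/ε) and work Õ(N/ε), due to Diakonikolas and Kornowski [DK26]. They also prove a nearly matching lower bound for deterministic algorithms that access the matrix only through matrix–vector products.
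- **Mixed LPs.** Mahoney, Rao, Wang and Zhang obtain depth $\tilde O(\varepsilon^{-3})$ [MRWZ16], and according to [DK26] no known result has depth better than $\varepsilon^{-2}$. Young obtains work $\tilde O(N/\varepsilon^2)$ [You14]. Bounds with leading term $N/\varepsilon$ carry either a width factor [BSW19] or further terms with higher powers of $1/\varepsilon$ [CQ18].
- **Packing SDPs.** The best bound is $\tilde O(\varepsilon^{-2})$ iterations; see [ALO16, PTZ16] and the account in [JLLPT20].
- **Mixed and covering SDPs.** Width-independent algorithms were proposed for (MPC) in [JY12], and for semidefinite covering constraints in [JLLPT20]. Both analyses contain errors, as documented in [JLLPT20]. Its authors call the question "an important open problem in positive semidefinite programming."
- **α-fair packing.** Diakonikolas, Fazel and Orecchia [DFO18] use $\tilde O((1-\alpha)^{-3}\varepsilon^{-2})$ iterations for $\alpha<1$, and $\tilde O(\max\{\alpha^3,(\alpha-1)^{-1}\}/\varepsilon)$ for $\alpha>1$, up to logarithms of the width. For $\alpha=1$, Õ(1/ε) iterations suffice [CMP22].

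### New results

**Theorem 1.** *A deterministic algorithm ε-solves (MPC) in*

$$O\big(\varepsilon^{-1}\log^3 m\,\log^2(mn/\varepsilon)\big)$$

*iterations. Each iteration has polylogarithmic depth. It uses Õ(N) work and $O(\log(mn/\varepsilon))$ multiplications of $m_p\times m_p$ matrices, which are diagonal if the $P_j$ are. In particular, mixed packing–covering LPs can be ε-solved in depth Õ(1/ε) and work Õ(N/ε).*

The α-fair packing problem maximizes $\sum_j x_j^{1-\alpha}/(1-\alpha)$, or $\sum_j\ln x_j$ when $\alpha=1$, subject to $Ax\le\mathbf 1$ and $x\ge0$, where $A\ge 0$. Equivalently, it maximizes the power mean $\mathcal M(x)$ of exponent $1-\alpha$. Up to constants, the guarantee of [DFO18] is a $(1-\varepsilon)$-approximation of $\mathcal M$.

**Corollary 2.** *For every $\alpha\in[0,\infty)$, a feasible $x$ with $\mathcal M(x)\ge(1-\varepsilon)\mathrm{OPT}$ can be found in arithmetic depth Õ(1/ε) and work $\tilde O(N/\varepsilon+n/\varepsilon^2)$. The bounds depend on neither α nor the width.*

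The lower bounds concern Boolean circuits of fan-in two. They therefore cover arbitrary finite-precision parallel algorithms, including randomized ones. *Quasi-polynomial* in $n$ means $2^{(\log n)^{O(1)}}$.

**Theorem 3.** *Suppose that for some $c\in(0,1)$, the value of a packing LP of bit length $N$ can be approximated within a factor $1+\varepsilon$ by circuits of depth $\tilde O(\varepsilon^{-(1-c)})$ and size quasi-polynomial in $N/\varepsilon$. Then for every $\nu>0$, every language in P has circuits of quasi-polynomial size and depth $O(n^\nu)$.*

**Theorem 4.** *Fix $\nu>0$. Suppose that circuits of quasi-polynomial size and polylogarithmic depth approximate either of the following values within a factor $2^{(\log N)^{1-\nu}}$, on inputs of bit length $N$:*

1. *$\ell_1$ regression, $\min\{\|f\|_1:\sum_i f_ia_i=b\}$;*
2. *the covering SDP $\min\{\sum_i x_i: x\ge0,\ \sum_i x_iC_i\succeq I\}$ with $C_i\succeq0$.*

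*Then every language in P has circuits of quasi-polynomial size and polylogarithmic depth. This holds even if the $C_i$ have rank one and all entries are rationals with $O(\log N)$ bits.*

The instances in Theorem 4 have polynomially bounded width. So, barring this collapse, the question of [JLLPT20] has a negative answer for semidefinite covering constraints. By Theorem 1 it has a positive answer for linear covering constraints.

**Scope.** Our algorithm uses global sums, so it is parallel but not local in the sense of [DFO18]. For pure LPs, [DK26] has fewer logarithmic factors. Theorems 3 and 4 are conditional lower bounds.

### Ideas and credit

The algorithm combines a regularizer of the kind introduced by Sherman [She17] (see also [BSW19, JT23]) with optimistic updates [RS13]. Three further ingredients remove the width.

1. A lifting makes the covering constraints bounded at a solution, on a domain closed under coordinatewise minima. Per-entry auxiliary variables also appear, in a different form, in [DK26].
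2. A cap on the growth of each coordinate, related to gradient truncation [AO15], and one valid cut per iteration together keep every iterate bounded.
3. The cost of the cap is second order in the Hellinger distance between consecutive dual iterates. We therefore never need the matrix monotonicity claims that broke earlier analyses.

The hardness proofs use low-degree extensions, as in [FK97, GKR08], and reversible computation [Ben73]. Kalai, Raz and Regev [KRR16] used proof-system techniques for quasi-polynomial hardness of general LPs with preprocessing. Exact positive LP is P-complete [TX98].

## 2. The algorithm

Products, logarithms, square roots, absolute values and minima of vectors are taken entrywise. For symmetric matrices, $\langle X,Y\rangle=\operatorname{tr}XY$. We assume $\varepsilon\le1/10$ and $7\varepsilon$-solve the problem; rescaling ε gives Theorem 1.

### 2.1 Lifting

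If $P_j=0$, make $x_j$ large enough to satisfy every row with $C_{ij}>0$, and delete that variable and those rows. Rescale the other variables so that $\operatorname{tr}P_j=1$.

Delete every row of $C$ that has an entry larger than $n/\varepsilon$. At the end we add $\varepsilon/n$ to every $x_j$. This satisfies the deleted rows and adds at most $\varepsilon I$ to $P(x)$.

Introduce a variable $q_{ij}$ for each nonzero $C_{ij}$, and write $u=(x,q)\in\mathbb R^M$. With $\delta=\varepsilon^2/n^2$, define

$$K=\{u\ge\delta\mathbf 1:\ q_{ij}\le x_j\},\qquad A(u)=P(x)\oplus\operatorname{diag}\Big(\sum_jC_{ij}q_{ij}\Big)_i=\sum_{k=1}^M u_kA_k .$$

Each $A_k$ is PSD, and $A(\delta\mathbf 1)\preceq\varepsilon I$. The set $K$ is convex. It is closed under minima and under multiplication by scalars $\ge1$.

Let $J=I\oplus(-I)$ and $F(u)=J(A(u)-I)$. Then $JA_k=s_kA_k$ for a sign vector $s\in\{\pm1\}^M$.

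If $x^*$ is feasible, put $q^*_{ij}=x^*_j/(Cx^*)_i$ and $u^*=(x^*,q^*)+\delta\mathbf 1$. Then

$$u^*\in K,\qquad A(u^*)\preceq2I,\qquad F(u^*)\preceq\varepsilon I. \tag{1}$$

Conversely, suppose $\bar u=(\bar x,\bar q)\in K$ and $F(\bar u)\preceq2\varepsilon I$. Then $P(\bar x)\preceq(1+2\varepsilon)I$ and $C\bar x\ge(1-2\varepsilon)\mathbf 1$. Hence $(\bar x+\frac\varepsilon n\mathbf 1)/(1-2\varepsilon)$ is a $7\varepsilon$-solution.

It therefore suffices to find such a $\bar u$ whenever a point $u^*$ as in (1) exists. If the resulting candidate fails the constraints, we report infeasibility.

### 2.2 The iteration

Set

$$\kappa=\ln m,\quad L=\ln\frac{10m}{\delta},\quad\gamma=\frac1{160\kappa},\quad\theta=\frac{\gamma}{12L^2},\quad\mu=\frac1{mM},\quad T=\Big\lceil\frac{2\kappa}{\theta\gamma\varepsilon}\Big\rceil .$$

Define $\psi(u)=u\ln u-u$, $\operatorname{Gibbs}(X)=e^X/\operatorname{tr}e^X$ and $A^*(Z)=(\langle Z,A_k\rangle)_k$. For the iterates $u_t$, write

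$$\ell_t=\ln u_t,\qquad F_t=F(u_t),\qquad\sigma_t=A(\psi(u_t)),\qquad S_t=\gamma\sum_{i=1}^tF_i .$$

Start with $u_{-1}=u_0=\delta\mathbf 1$, $W_0=-\sigma_0$, $Z_0=\operatorname{Gibbs}(\theta W_0)$ and $d_0=A^*(Z_0)+\mu\mathbf 1$. For $t=1,\dots,T$, do the following.

**Step 1 (dual update).** Put $W_t=S_{t-1}+\gamma F_{t-1}-\sigma_{t-1}$ and

$$Z_t=\operatorname{Gibbs}(\theta W_t),\qquad d_t=A^*(Z_t)+\mu\mathbf 1,\qquad g_t=s\,A^*(Z_t).$$

**Step 2 (cap and cut).** Put

$$y_t=\min\{d_{t-1}\ell_{t-1}-\gamma g_t,\ \ d_t(\ell_{t-1}+2\gamma\mathbf 1)\},$$

$$U_t=\operatorname{Gibbs}(\kappa A(u_{t-1})),\qquad c_t=A^*(U_t).$$

**Step 3 (primal update).** For $\lambda\ge0$, let

$$u(\lambda)=\operatorname*{argmin}_{u\in K}\ \langle d_t,\psi(u)\rangle+\langle\lambda c_t-y_t,u\rangle .$$

Find $\lambda\ge0$ such that $\langle c_t,u(\lambda)\rangle\le3$, and such that $\langle c_t,u(\lambda)\rangle\ge2$ if $\lambda>0$. Set $u_t=u(\lambda)$.

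Return $\bar u=\frac1T\sum_{t=1}^Tu_t$.

### 2.3 What Step 3 guarantees

The analysis uses only three properties of $u_t$. We state them with slack to allow for rounding:

- **(a)** $u_t\in K$ and $u_t\le(1+4\gamma)u_{t-1}$;
- **(b)** $\langle c_t,u_t\rangle\le4$;
- **(c)** $\langle d_t\ell_t-y_t,\,u^*-u_t\rangle\ge-1/T$, if $u^*$ satisfies (1).

For (a), let $v=e^{2\gamma}u_{t-1}\in K$. The objective in Step 3 is separable. Since $y_t\le d_t\ln v$ and $c_t\ge0$, its $k$th term is strictly increasing on $[v_k,\infty)$. As $\min\{u(\lambda),v\}\in K$, optimality forces $u(\lambda)\le v\le(1+3\gamma)u_{t-1}$, for every $\lambda\ge0$.

Property (b) is immediate.

For (c), first-order optimality gives $\langle d_t\ell_t+\lambda c_t-y_t,u^*-u_t\rangle\ge0$. Also $\lambda\langle c_t,u^*-u_t\rangle\le0$, because $\langle c_t,u^*\rangle=\langle U_t,A(u^*)\rangle\le2$.

Section 3.4 shows that a suitable λ exists and can be found quickly.

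## 3. Proof of Theorem 1

Let $H(Z)=-\operatorname{tr}Z\ln Z$, which lies in $[0,\kappa]$ for our density matrices. Let $D(Z\|Z')=\operatorname{tr}Z(\ln Z-\ln Z')$. Directly from the definitions, for every density matrix $Z$,

$$\langle Z,X\rangle+H(Z)=\ln\operatorname{tr}e^X-D(Z\,\|\operatorname{Gibbs}(X)). \tag{2}$$

### 3.1 The iterates stay bounded

**Lemma 5.** *For all $t$, $A(u_t)\preceq10I$. Consequently $\delta\mathbf 1\le u_t\le10m\mathbf 1$ and $|\ell_t|\le L\mathbf 1$.*

*Proof.* Let $\Phi(u)=\kappa^{-1}\ln\operatorname{tr}e^{\kappa A(u)}$, so that $\Phi(u)\ge\lambda_{\max}(A(u))$. We show $\Phi(u_t)\le10$ by induction. Initially $\Phi(u_0)\le1+\varepsilon$.

Put $v=u_t/(1+4\gamma)$, so $v\le u_{t-1}$ by (a). Let $Y=A(u_{t-1}-v)/10$. Then $0\preceq Y\preceq I$, so $e^{-Y}\preceq I-Y/2$. Also $\kappa A(v)\preceq\kappa A(u_{t-1})-Y$. Monotonicity of the trace exponential and the Golden–Thompson inequality $\operatorname{tr}e^{X+X'}\le\operatorname{tr}e^Xe^{X'}$ give

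$$\operatorname{tr}e^{\kappa A(v)}\le\big(1-\tfrac12\langle U_t,Y\rangle\big)\operatorname{tr}e^{\kappa A(u_{t-1})}.$$

By (2), $\langle U_t,A(u_{t-1})\rangle\ge\Phi(u_{t-1})-1$. By (b), $\langle U_t,A(v)\rangle\le4$. Hence

$$\kappa\Phi(v)\le\kappa\Phi(u_{t-1})-\frac{\Phi(u_{t-1})-5}{20}\le10\kappa-\frac14,$$

where the last step holds because the middle expression is increasing in $\Phi(u_{t-1})$. Finally, $A(u_t)\preceq A(v)+40\gamma I$ and $40\gamma\kappa=1/4$. So $\Phi(u_t)\le10$.

The coordinate bounds follow from $\sum_jx_j=\operatorname{tr}P(x)\le10m$ and $q_{ij}\le x_j$. ∎

### 3.2 Hellinger estimates

For $t\ge1$, measure the dual and primal movement by

$$h_t=\big\|Z_t^{1/2}-Z_{t-1}^{1/2}\big\|_F,\qquad\xi_t=\big\|a_{t-1}(\sqrt{u_t}-\sqrt{u_{t-1}})\big\|_2,\qquad\text{where } a_t=\sqrt{d_t}.$$

Put $h_0=\xi_0=0$.

For positive scalars, $\ln z\le z-1$ gives

$$\operatorname{kl}(p,p'):=p\ln(p/p')-p+p'\ge(\sqrt p-\sqrt{p'})^2.$$

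If $(p_i,v_i)$ and $(p'_j,v'_j)$ are the eigenpairs of $Z_t$ and $Z_{t-1}$, it follows that

$$D(Z_t\|Z_{t-1})=\sum_{i,j}\langle v_i,v'_j\rangle^2\operatorname{kl}(p_i,p'_j)\ge\sum_{i,j}\langle v_i,v'_j\rangle^2\Big(\sqrt{p_i}-\sqrt{p'_j}\Big)^2=h_t^2. \tag{3}$$

In the matrix case, a single coordinate of $d_t$ can change by a large factor in one step. The next lemma controls these changes in aggregate.

**Lemma 6.** *If $w\ge0$ and $A(w)\preceq\beta I$, then $\langle w,(a_t-a_{t-1})^2\rangle\le\beta h_t^2$.*

*Proof.* We have $\sqrt{\langle Z,A_k\rangle}=\|A_k^{1/2}Z^{1/2}\|_F$. Adding μ under two square roots can only shrink their difference. So the triangle inequality gives

$$(a_t-a_{t-1})_k^2\le\big\langle A_k,(Z_t^{1/2}-Z_{t-1}^{1/2})^2\big\rangle .$$

Multiply by $w_k$ and sum over $k$. ∎

### 3.3 The potential

Assume $u^*$ satisfies (1), and define

$$E_t=\langle Z_t,S_t\rangle+H(Z_t)/\theta,\qquad R_t=\langle d_t,\,u_t-u^*\ell_t\rangle .$$

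**Dual change.** Let $\Delta_t=(\gamma F_t-\sigma_t)-(\gamma F_{t-1}-\sigma_{t-1})$, so $\Delta_0=0$. Then $W_t=S_t-\sigma_t-\Delta_t$ for all $t\ge0$. Apply (2) with $X=\theta W_{t-1}$, once to $Z_t$ and once to $Z_{t-1}$. Subtracting and using (3),

$$E_t-E_{t-1}\le\gamma\langle Z_t,F_t\rangle+\langle Z_t-Z_{t-1},\sigma_{t-1}+\Delta_{t-1}\rangle-h_t^2/\theta. \tag{4}$$

**Primal change.** Write $y_t=d_{t-1}\ell_{t-1}-\gamma g_t-e_t$, where $e_t\ge0$ is the amount removed by the cap. Since $\langle e_t,u_t\rangle\ge0$, property (c) gives

$$\gamma\langle g_t,u_t-u^*\rangle\le\langle d_t\ell_t-d_{t-1}\ell_{t-1},u^*-u_t\rangle+\langle e_t,u^*\rangle+1/T .$$

The left side equals $\gamma\langle Z_t,F_t-F(u^*)\rangle$, which is at least $\gamma\langle Z_t,F_t\rangle-\gamma\varepsilon$. Expanding coordinatewise shows that the first term on the right equals

$$R_{t-1}-R_t-\langle d_t-d_{t-1},\psi(u_t)\rangle-\langle d_{t-1},\operatorname{kl}(u_t,u_{t-1})\rangle .$$

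Here $\langle d_t-d_{t-1},\psi(u_t)\rangle=\langle Z_t-Z_{t-1},\sigma_t\rangle$, and the last inner product is at least $\xi_t^2$. Therefore

$$R_t-R_{t-1}\le\gamma\varepsilon+\frac1T-\gamma\langle Z_t,F_t\rangle-\langle Z_t-Z_{t-1},\sigma_t\rangle+\langle e_t,u^*\rangle-\xi_t^2. \tag{5}$$

Adding (4) and (5) cancels the first-order terms:

$$(E_t+R_t)-(E_{t-1}+R_{t-1})\le\gamma\varepsilon+\frac1T+\langle e_t,u^*\rangle+X_t-\frac{h_t^2}\theta-\xi_t^2, \tag{6}$$

where $X_t=\langle Z_t-Z_{t-1},\ \Delta_{t-1}-(\sigma_t-\sigma_{t-1})\rangle$. We now show that the two negative terms absorb $\langle e_t,u^*\rangle$ and $X_t$.

**The cost of the cap.** Let $z=|a_t-a_{t-1}|$, so that $|d_t-d_{t-1}|\le2a_tz+z^2$. Using $|g_t|\le d_t$ and Lemma 5,

$$e_t\le\big(L|d_t-d_{t-1}|-\gamma d_t\big)_+\le\big(Lz^2+2La_tz-\gamma a_t^2\big)_+\le\Big(L+\frac{L^2}\gamma\Big)z^2 .$$

Lemma 6 with $w=u^*$ now gives

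$$\langle e_t,u^*\rangle\le4L^2h_t^2/\gamma. \tag{7}$$

**The cross term.** On $[\delta,10m]$ we have $|\psi'|\le L$. So both $\Delta_i$ and $\sigma_i-\sigma_{i-1}$ have the form $A(w)$ with $|w|\le2L|u_i-u_{i-1}|$. Hence

$$X_t\le2L\sum_{i\in\{t-1,t\}}\big\langle|d_t-d_{t-1}|,\,|u_i-u_{i-1}|\big\rangle .$$

Let $b_i=|\sqrt{u_i}-\sqrt{u_{i-1}}|$ and $b_i^+=\sqrt{u_i}+\sqrt{u_{i-1}}$. By Lemma 5, $A((b_i^+)^2)\preceq40I$. By Lemma 6, for all $i\ge0$ and $j\ge1$,

$$\|(a_j-a_{j-1})b_i\|_2\le\|(a_j-a_{j-1})b_i^+\|_2\le7h_j .$$

Factoring both differences of squares and applying Cauchy–Schwarz gives

$$\big\langle|d_t-d_{t-1}|,|u_i-u_{i-1}|\big\rangle\le7h_t\,\|(a_t+a_{t-1})b_i\|_2 .$$

For $i=t$, write $a_t+a_{t-1}=2a_{t-1}+(a_t-a_{t-1})$. The last norm is then at most $2\xi_t+7h_t$.

For $i=t-1\ge1$, write $a_t+a_{t-1}=2a_{t-2}+2(a_{t-1}-a_{t-2})+(a_t-a_{t-1})$. The norm is then at most $2\xi_{t-1}+14h_{t-1}+7h_t$. For $i=0$ it vanishes. Thus

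$$X_t\le28Lh_t(\xi_t+\xi_{t-1})+196Lh_t(h_t+h_{t-1}).$$

Using $28Lh\xi\le\xi^2/2+392L^2h^2$ and summing over $t$,

$$\sum_tX_t\le\sum_t\xi_t^2+1200L^2\sum_th_t^2. \tag{8}$$

**Conclusion.** Since $1/\gamma\ge160$, we have $1/\theta\ge4L^2/\gamma+1200L^2$. Summing (6) and using (7) and (8),

$$E_T+R_T\le E_0+R_0+\gamma\varepsilon T+1 .$$

We bound the boundary terms.

- $E_0\le\kappa/\theta$.
- By Lemma 5, (1) and the choice of μ, we have $\langle d_t,u_t\rangle\le20$ and $\langle d_t,u^*\rangle\le4$. So $|R_t|\le24L$.
- Since $|\psi(u_t)|\le2Lu_t$, the matrix $S_T-W_T=\gamma(F_T-F_{T-1})+\sigma_{T-1}$ has operator norm at most $21L$. By (2), $E_T\ge\lambda_{\max}(W_T)-21L\ge\lambda_{\max}(S_T)-42L$.

Therefore

$$\lambda_{\max}(S_T)\le\kappa/\theta+91L+\gamma\varepsilon T\le2\kappa/\theta+\gamma\varepsilon T\le2\gamma\varepsilon T .$$

As $F$ is affine, $F(\bar u)=S_T/(\gamma T)\preceq2\varepsilon I$, as required. The number of iterations is $T=O(\kappa^3L^2/\varepsilon)$.

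### 3.4 Implementing an iteration

In this subsection "poly" means $(mn/\varepsilon)^{O(1)}$. By induction, Lemma 5 applies to all earlier iterates.

**Computing $u(\lambda)$.** The problem splits into the blocks $(x_j,(q_{ij})_i)$. Let $v=\exp((y_t-\lambda c_t)/d_t)$, stored through its logarithm, and index $v$ and $d=d_t$ like $u$. For fixed $x_j\ge\delta$, the optimal $q_{ij}$ is $\min\{x_j,\max\{\delta,v_{ij}\}\}$. The remaining function of $x_j$ has derivative

$$d_j\ln(x_j/v_j)+\sum_id_{ij}\min\{0,\ln(x_j/v_{ij})\}.$$

This is a strictly increasing, piecewise linear function of $\ln x_j$. Sorting and prefix sums find its root, and the optimal $x_j$ is the larger of the root and δ. All blocks together take $\tilde O(M)$ work and polylogarithmic depth.

**Finding λ.** The entries of $d_t$, $1/d_t$, $c_t$ and $|y_t|$ are at most poly. Every $u(\lambda)$ lies in $[\delta,20m]^M$, where the objective is $\mu/(20m)$-strongly convex. So $u(\lambda)$ is poly-Lipschitz in λ.

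Comparing $u(\lambda)$ with the feasible point $\delta\mathbf 1$ gives $\langle c_t,u(\lambda)\rangle\le\varepsilon+\text{poly}/\lambda$. If $\langle c_t,u(0)\rangle\le5/2$, take $\lambda=0$. Otherwise, bisection on $[0,\text{poly}]$ toward the value $5/2$ finds a suitable λ in $O(L)$ steps.

**Precision and exponentials.** Regard all quantities in Steps 1–3 as defined exactly from the stored earlier iterates. Because of the slack in (a)–(c), it suffices to store a point $u_t\in K$ within 1/poly of $u(\lambda)$. So rounding errors do not compound across iterations.

By strong convexity, it then suffices to know the Gibbs states to additive error 1/poly. Their exponents $X$ have norm at most poly. They are therefore obtained by squaring $I+X/2^r$ a total of $r=O(L)$ times, normalizing the trace each time. Polylogarithmically many bits of precision suffice throughout.

The rest of an iteration consists of $O(1)$ applications of $A$ and $A^*$. This completes the proof of Theorem 1. ∎

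## 4. Fair packing: proof of Corollary 2

In this section $A$ is the packing matrix, which has no zero column, and $s=1-\alpha$. Scale each column to have maximum entry 1. Up to a constant factor, the objective becomes a weighted power mean $\mathcal M(x)=(\sum_jw_jx_j^s)^{1/s}$ with $\sum_jw_j=1$. For $s=0$ it is the weighted geometric mean.

The feasible set lies in $[0,1]^n$ and contains $\mathbf 1/n$. Let $\mathcal G$ be the set of powers of $1+\varepsilon$ in $[\varepsilon/(2n),1]$. For an optimal $x^*$, round $(1-\varepsilon)x^*+\frac\varepsilon n\mathbf 1$ down to $\mathcal G^n$. This gives a feasible grid point of value $(1-O(\varepsilon))\mathrm{OPT}$.

Put $L'=\ln(8n/\varepsilon)$ and

$$h(z)=\int_{\varepsilon/(4n)}^z\tau^{s-1}d\tau\quad(s\ge0),\qquad h(z)=\int_z^2\tau^{s-1}d\tau\quad(s<0).$$

The function $h$ is concave and increasing in the first case, and convex and decreasing in the second. In both cases $\sum_jw_jh(x_j)=h(\mathcal M(x))$. On $[\varepsilon/(2n),1]$ we have $0<h(z)\le L'z^s$, and hence

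$$\Big|\frac{d\ln h}{d\ln z}\Big|\ge\frac1{L'}. \tag{9}$$

For a target $\nu\in\mathcal G$, introduce variables $\lambda_{jg}\ge0$ for $g\in\mathcal G$, and let $x_j=\sum_gg\lambda_{jg}$. Impose the constraints

$$Ax\le\mathbf 1,\qquad\sum_g\lambda_{jg}=1\ \text{ for all } j,\qquad\sum_{j,g}w_j\lambda_{jg}h(g)\ \begin{cases}\ge h(\nu),&s\ge0,\\ \le h(\nu),&s<0.\end{cases}$$

This is a mixed packing–covering LP. It is feasible whenever some feasible grid point has value at least ν.

Solve it to accuracy $\varepsilon'=\varepsilon/L'$, and normalize each $(\lambda_{jg})_g$ to sum to 1. Then $Ax\le(1+\varepsilon')\mathbf 1$. Jensen's inequality gives $h(\mathcal M(x))\ge h(\nu)/(1+\varepsilon')$ if $s\ge0$, and $h(\mathcal M(x))\le(1+\varepsilon')h(\nu)$ if $s<0$. By (9), $\mathcal M(x)\ge e^{-\varepsilon}\nu$. Binary search over ν, followed by division by $1+\varepsilon'$, gives a feasible $(1-O(\varepsilon))$-approximation.

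The algorithm of Theorem 1 accesses packing rows only through matrix–vector products. Here these cost $O(N+n|\mathcal G|)$, and the covering rows have $O(n|\mathcal G|)$ nonzeros. Since $|\mathcal G|=\tilde O(1/\varepsilon)$, the stated bounds follow. ∎

## 5. The exponent of 1/ε: proof of Theorem 3

**Lemma 7.** *Evaluating a fixed circuit of size $S$ and depth $D$ reduces to $(1+\varepsilon)$-approximating a packing LP, with $1/\varepsilon=O(D\log S)$. The reduction has size $2^{O(\log^2S)}$ and depth $(\log S)^{O(1)}$.*

The lemma implies the theorem as follows. Under the theorem's hypothesis, every circuit has an equivalent one of size quasi-polynomial in $S$ and depth $D^{1-c}(\log S)^{O(1)}$. Repeating this a constant number $i$ of times keeps the size quasi-polynomial and gives depth $D^{(1-c)^i}(\log S)^{O(1)}$. For a language in P, both $S$ and $D$ are $n^{O(1)}$, so a large enough $i$ gives depth $O(n^\nu)$.

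*Proof of Lemma 7.* We may assume that the circuit has $O(D)$ layers of NAND gates. Each layer is indexed by $\{0,1\}^k$, with $k=O(\log S)$, and the output is gate $0$ of the last layer. Let $\mathbb F$ be a field of prime order $q$, chosen below.

**Arithmetization** (as in [GKR08]). Let $V_l:\mathbb F^k\to\mathbb F$ be the multilinear extension of the values in layer $l$. Let $\omega_l(z,a,b)$ be the multilinear extension of the predicate "gate $z$ of layer $l$ reads the ordered pair of gates $(a,b)$". Then

$$V_l(z)=\sum_{a,b\in\{0,1\}^k}\omega_l(z,a,b)\big(1-V_{l-1}(a)V_{l-1}(b)\big).$$

Define polynomials $f_0,\dots,f_T$ on $\Omega=\mathbb F^{3k}$, starting from $f_0(z,a,b)=V_0(z)$. For each layer, one step forms the summand above. Then $2k$ steps each sum one coordinate of $(a,b)$ over $\{0,1\}$. A last step sets $f_T\equiv f_{T-1}(0)$, which is the output bit.

Thus $T=O(Dk)$, every $f_t$ has total degree at most $5k$, and

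$$f_t(p)=G_t\big(p,\,f_{t-1}(\pi_t^0p),\,f_{t-1}(\pi_t^1p)\big)$$

for maps $G_t,\pi_t^0,\pi_t^1$ that do not depend on the input. Choose $q=O(kT)$ with $q\ge20kT+2$.

**Variables.** For $1\le t\le T$ and $p,y\in\Omega$, consider the curve

$$\Gamma(\tau)=(1-\tau)\pi_t^0p+\tau\,\pi_t^1p+\tau(\tau-1)y .$$

There is a variable $x(t,p,y,w)\ge0$ for each univariate polynomial $w$ of degree at most $10k$. Its *claim* is $G_t(p,w(0),w(1))$. It is *honest* if $w=f_{t-1}\circ\Gamma$, in which case its claim is $f_t(p)$.

Delete the dishonest variables with $t=1$. Also delete the variables with $t=T$ whose claim is not 1. Only the first deletion depends on the input. It is computable in polylogarithmic depth, because $f_0$ is linear in the input bits.

**The LP.** For a condition $\mathcal E$ on $(p,y,\tau,w)$, define the nonnegative linear form

$$x_t[\mathcal E]=\mathbb E_{p,y,\tau}\sum_wx(t,p,y,w)\,\mathbf 1_{\mathcal E},$$

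where $p,y$ are uniform in Ω and τ is uniform in $\mathbb F\setminus\{0,1\}$. Note that $\Gamma(\tau)$ is then uniform in Ω. Let $\mu_t$ be this form with no condition imposed.

The LP maximizes $\sum_t\mu_t$ subject to $\mu_t\le1$ for all $t$ and, for all $t\ge2$, $p'\in\Omega$ and $v\in\mathbb F$,

$$|\Omega|\,x_{t-1}[\,p=p',\ \text{claim}=v\,]+|\Omega|\,x_t[\,\Gamma(\tau)=p',\ w(\tau)\ne v\,]\le1. \tag{10}$$

This is a packing LP of size $q^{O(k)}=2^{O(\log^2S)}$.

**If the output is 1,** no honest variable was deleted. Set the honest variables to 1 and the others to 0. The two terms of (10) become $\mathbf 1[v=f_{t-1}(p')]$ and $\mathbf 1[v\ne f_{t-1}(p')]$. So this solution is feasible and has value $T$.

**If the output is 0,** take any feasible solution and let $\eta_t=x_t[\text{honest}]$. Average (10) over $p'$, with $v=f_{t-1}(p')$. The first term averages to at least $\eta_{t-1}$.

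A dishonest $w$ agrees with $f_{t-1}\circ\Gamma$ on at most a fraction $10k/(q-2)\le1/(2T)$ of the values τ. So the second term averages to at least $\mu_t-\eta_t-1/(2T)$. Hence

$$\mu_t\le1+\frac1{2T}+\eta_t-\eta_{t-1}\qquad(t\ge2).$$

The deletions give $\eta_1=\mu_1$ and $\eta_T=0$. Summing over $t$ yields $\sum_{t=1}^T\mu_t\le T-\frac12$.

Accuracy $\varepsilon=1/(5T)$ distinguishes the two cases. ∎

## 6. Semidefinite covering: proof of Theorem 4

Fix a NAND circuit of size $S$ and an input. Let $\mathbb F$ be a field of prime order $q$, chosen at the end.

**A reversible program.** Use registers over $\mathbb F$, all initially zero, and instructions of the form

$$r_i\leftarrow r_i+g(r_j),\qquad i\ne j,\quad g:\mathbb F\to\mathbb F .$$

An input bit is loaded using a constant $g$. A NAND gate adds its two inputs into a fresh register $r$, and then adds $\mathbf 1[r\ne2]$ to another fresh register. After evaluating the circuit, copy its output into a fresh register and undo all earlier instructions in reverse order.

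The program has $T=O(S)$ instructions $(i_t,j_t,g_t)$. Its final state is zero exactly when the circuit outputs 0.

Index the registers by $\{0,1\}^k$, where $2\le k=O(\log S)$, and assume $q\ge2k$. Let $f_t:\mathbb F^k\to\mathbb F$ be the multilinear extension of the state after step $t$. Let $\chi_i$ be the multilinear extension of the indicator of register $i$. Then $f_0=0$ and

$$f_t=f_{t-1}+g_t(f_{t-1}(j_t))\,\chi_{i_t}.$$

**The vectors.** Work in the real vector space with orthonormal basis $e[t,p,v]$, for $0\le t\le T$, $p\in\mathbb F^k$ and $v\in\mathbb F$.

For $t\ge1$ and $y\in\mathbb F^k$, let $\Gamma(\tau)=j_t+\tau y$. For each univariate polynomial $w$ of degree at most $k$, put

$$w'=w+g_t(w(0))\,(\chi_{i_t}\circ\Gamma),$$

$$a_{t,y,w}=\sum_{\tau\ne0}\Big(e[t-1,\Gamma(\tau),w(\tau)]-e[t,\Gamma(\tau),w'(\tau)]\Big).$$

The columns $a_i$ of the instance are these vectors together with all basis vectors. The target is

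$$b=\sum_p\big(e[0,p,0]-e[T,p,0]\big).$$

Each column depends on at most one instruction, and hence on at most one input bit. For the analysis only, define $\phi_t=\sum_pe[t,p,f_t(p)]$ and $\phi=\sum_{t=0}^T\phi_t$.

**If the output is 0,** then $f_T=0$, so $b=\phi_0-\phi_T$. For $w=f_{t-1}\circ\Gamma$ we have $w'=f_t\circ\Gamma$. For fixed $\tau\ne0$, the map $y\mapsto\Gamma(\tau)$ is a bijection of $\mathbb F^k$. Therefore

$$\sum_ya_{t,y,f_{t-1}\circ\Gamma}=(q-1)(\phi_{t-1}-\phi_t).$$

Summing over $t$ gives $b=\sum_i\lambda_ia_i$ with $\lambda_i\ge0$ and

$$\sum_i\lambda_i=\Lambda_0:=\frac{Tq^k}{q-1}. \tag{11}$$

**If the output is 1,** then $f_T$ is a nonzero polynomial of degree at most $k$. By the Schwartz–Zippel lemma it vanishes on at most a fraction $k/q$ of $\mathbb F^k$. So $\langle\phi,b\rangle\ge q^k/2$.

We claim that $|\langle\phi,a_i\rangle|\le k$ for every column. This is clear for basis vectors. For the other columns,

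$$\langle\phi,a_{t,y,w}\rangle=\#\{\tau\ne0:w(\tau)=f_{t-1}(\Gamma(\tau))\}-\#\{\tau\ne0:w'(\tau)=f_t(\Gamma(\tau))\}.$$

If $w=f_{t-1}\circ\Gamma$, both counts equal $q-1$ and the difference is zero.

Suppose instead that $w\ne f_{t-1}\circ\Gamma$. Since $\chi_{i_t}(j_t)=0$, we have $w'(0)=w(0)$, so the map $w\mapsto w'$ is injective. Hence $w'\ne f_t\circ\Gamma$ as well. Distinct polynomials of degree at most $k$ agree at no more than $k$ points, so both counts lie in $[0,k]$. This proves the claim.

Pairing with φ now shows that every representation of $b$ by the columns has $\ell_1$ norm at least

$$\Lambda_1:=\frac{q^k}{2k}. \tag{12}$$

So the gap for $\ell_1$ regression is $\Lambda_1/\Lambda_0=(q-1)/(2kT)$.

**The covering SDP.** Let $B=I+bb^\top$, whose inverse is $I-bb^\top/(1+\|b\|^2)$. Put $C_i=B^{-1}a_ia_i^\top B^{-1}$ and $\beta=2+\|b\|^2=2+2q^k$. The constraint $\sum_ix_iC_i\succeq I$ is equivalent to

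$$\sum_ix_ia_ia_i^\top\succeq B^2=I+\beta\,bb^\top. \tag{13}$$

If the output is 0, then (11) and Cauchy–Schwarz give $bb^\top\preceq\Lambda_0\sum_i\lambda_ia_ia_i^\top$. The basis vectors cover $I$ at cost $(T+1)q^{k+1}\le\beta\Lambda_0^2$. So the optimum is at most $2\beta\Lambda_0^2$.

If the output is 1, evaluate the quadratic forms in (13) at φ. This gives $k^2\sum_ix_i\ge\beta q^{2k}/4$, so the optimum is at least $\beta\Lambda_1^2$. The gap is therefore at least $(q-1)^2/(8k^2T^2)$.

**Parameters.** Fix an integer $r\ge2$ with $r/(r+1)>1-\nu$, and choose $q$ with $\log q=\Theta(\log^rS)$. Both instances have bit length $N=q^{\Theta(k)}$, so $\log N=O(\log^{r+1}S)$. Their entries have $O(\log N)$ bits, and each entry depends on at most one input bit.

For large $S$, both gaps are at least $\sqrt q=2^{\Omega((\log N)^{r/(r+1)})}$. This exceeds the square of $2^{(\log N)^{1-\nu}}$. The assumed approximation circuits therefore evaluate the original circuit in quasi-polynomial size and polylogarithmic depth. ∎
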